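\documentclass[11pt,oneside,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{conj}{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\g{{\mathfrak g}}
\newcommand\tr{\operatorname{tr}}
\newcommand\db{\overline{\partial}}

\begin{document}
\title[Calabi--Yau theorems on almost complex four-manifolds]
{Calabi--Yau theorems for non-integrable almost complex structures on four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Donaldson conjectured a priori estimates for the Calabi--Yau equation $\omega^2=\sigma$ on a closed $4$-manifold with a tamed almost complex structure $J$. We prove these estimates, and solve the equation for every volume form $\sigma$, in two situations. In the first, $J$ is close to the complex structure of an arbitrary K\"ahler surface and the class is close to a given K\"ahler class. In the second, $J$ makes a Lefschetz fibration pseudo-holomorphic and is integrable near the singular fibres, and the fibres have small area. It follows that every closed symplectic $4$-manifold has a blow-up on which Yau's theorem holds for some almost complex structure. For arbitrary $J$, we show that solvability is an open condition on $\sigma$ in the $L^1$ topology.
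\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
This paper is about the extent to which Yau's theorem \cite{Y} depends on integrability in real dimension four.

Let $J$ be an almost complex structure on a closed connected $4$-manifold $M$. A symplectic form $\Omega$ \emph{tames} $J$ if $\Omega(v,Jv)>0$ for $v\neq0$. It is \emph{compatible} with $J$ if it is also $J$-invariant. Donaldson \cite{D2} asked whether every tamed $J$ has a compatible form. Li and Tomassini \cite{LT} answered this for unimodular Lie algebras, Taubes \cite{Ta} for generic $J$ when $b^+=1$, and Tan, Wang, Zhou and Zhu \cite{TWZZ} treated the case $h_J^-=b^+-1$. A positive answer in general has recently appeared in \cite{OA}. Donaldson's question arose from the problem of prescribing the volume form of the compatible form, for which he proposed the following.

\begin{conj}[\cite{D2}]
Let $\Omega$ tame $J$ and let $\sigma$ be a smooth positive volume form. A $J$-compatible symplectic form $\omega$ with $[\omega]=[\Omega]$ and
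\begin{equation}\label{CY}
\omega^2=\sigma
\end{equation}
is bounded in $C^\infty$ in terms of $\Omega$, $J$ and $\sigma$.
\end{conj}

Here and below, ``in terms of'' means that the bounds are uniform when the data range over a compact set in the $C^\infty$ topology. To obtain existence when $b^+>1$, one has to let $[\omega]$ move in a subspace $H\subset H^2(M;\R)$ which is maximal positive definite for the intersection form.

\begin{definition}
We say that \emph{Yau's theorem holds for $(J,H)$} if, for every smooth positive volume form $\sigma$, there is exactly one $J$-compatible symplectic form $\omega$ with $\omega^2=\sigma$ and $[\omega]\in H$.
\end{definition}

Weinkove \cite{W} solved \eqref{CY} when the Nijenhuis tensor is small, but the smallness depends on $\sigma$. Tosatti, Weinkove and Yau \cite{TWY} reduced the Conjecture to an integral bound on a scalar potential, a reduction sharpened by Guo and Phong \cite{GP}. They also proved it under a curvature positivity condition, which holds near the Fubini--Study structure of $\C P^2$. On torus bundles, \eqref{CY} has been solved for volume forms with continuous symmetry \cite{TW,FLSV,BFV}. The preprint \cite{WZZZ} announces the full Conjecture by another method; we have not verified its argument and do not use it.

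Our first main result needs neither curvature positivity nor symmetry (see Section \ref{kahler}). For a K\"ahler surface, $H^-_{J_0}(M)$ is the space of classes of real parts of holomorphic $2$-forms.

\begin{theorem}\label{A}
Let $(M,J_0,\omega_0)$ be a compact K\"ahler surface. There are a $C^\infty$ neighbourhood $\mathcal U$ of $J_0$ among almost complex structures and a neighbourhood $\mathcal V$ of $[\omega_0]$ in $H^2(M;\R)$ such that:
\begin{itemize}
\item the Conjecture holds for all $J\in\mathcal U$, all $[\Omega]\in\mathcal V$ and all $\sigma$;
\item for every $J\in\mathcal U$, Yau's theorem holds for $(J,\ \R[\omega_0]\oplus H^-_{J_0}(M))$.
\end{itemize}
\end{theorem}

The point is that $\mathcal U$ does not depend on $\sigma$. Our second main result allows a large Nijenhuis tensor, and manifolds with no K\"ahler structure.

\begin{definition}\label{fibration}
A \emph{pseudo-holomorphic Lefschetz fibration} is a pseudo-holomorphic map $f$ from $(M,J)$ onto a closed Riemann surface $\Sigma$, with connected fibres and finitely many critical points, such that $J$ is integrable near each singular fibre, and each singular fibre is irreducible and has one critical point, near which $f=xy$ in holomorphic coordinates. There may be no singular fibres. We write $\beta=f^*\omega_\Sigma$ for the pull-back of an area form.
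\end{definition}

\begin{theorem}\label{C}
Let $f$ be a pseudo-holomorphic Lefschetz fibration on $(M,J)$ and let $\theta$ be a $J$-compatible symplectic form. Let $H'$ be a maximal positive definite subspace of $\{[\theta],[\beta]\}^\perp$. There is $t_0$ such that, for all $t\geq t_0$:
\begin{itemize}
\item the Conjecture holds for $J$, the class $[\theta+t\beta]$ and all $\sigma$;
\item Yau's theorem holds for $(J,\ \R[\theta+t\beta]\oplus H')$.
\end{itemize}
\end{theorem}

Together with Donaldson's theorem on Lefschetz pencils, this gives the following (see Section \ref{examples}).

\begin{cor}\label{blowup}
Every closed symplectic $4$-manifold has a blow-up carrying a pair $(J,H)$ for which Yau's theorem holds. In particular, such pairs exist with any finitely presented fundamental group.
\end{cor}

We also prove a stability result valid for every almost K\"ahler structure (see Section \ref{L1}).

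\begin{theorem}\label{B}
Let $\omega_0$ be a symplectic form compatible with $J_0$, and let $H\ni[\omega_0]$ be maximal positive definite. There are $\varepsilon>0$ and a $C^\infty$ neighbourhood $\mathcal U$ of $J_0$ with the following property. If $J\in\mathcal U$ and $\int_M|\sigma-\omega_0^2|<\varepsilon$, then \eqref{CY} has exactly one $J$-compatible solution with class in $H$, and it is bounded in $C^\infty$ in terms of $J$ and $\sigma$.
\end{theorem}

We do not settle the Conjecture in general: $\mathcal U$ in Theorem \ref{A} depends on the K\"ahler class, and $t_0$ in Theorem \ref{C} depends on $J$.

The proofs start, as in \cite{W}, from a decomposition $\omega=\Theta+dd^c\psi+d\xi$, in which the $1$-form $\xi$ measures the failure of the $\partial\db$-lemma. There are two new points. First, a pointwise bound on $\xi$ itself, with no bound on $d\xi$, implies all the estimates, and the required bound does not involve $\sigma$. Second, such a bound is available for \emph{all} compatible forms in the class. The potential $\psi$ can have logarithmic singularities, and $\xi$ is a singular integral of $\psi$, but a cancellation keeps $\xi$ bounded.

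Section \ref{prelim} collects notation and known results. Section \ref{criterion} proves the criterion for the estimates, and Section \ref{potentials} constructs the decomposition. Theorems \ref{A} and \ref{B} are proved in Section \ref{stability}, and Theorem \ref{C} in Section \ref{fibrations}. The last section contains the proof of Corollary \ref{blowup} and an application to compact quotients of Lie groups.

\section{Almost complex geometry on four-manifolds}\label{prelim}
\subsection{Notation}
For a $1$-form $\xi$ put $\xi^c=-\xi\circ J$, and let $d^c\psi=(d\psi)^c$. We write $\gamma=\gamma^++\gamma^-$ for the splitting of a $2$-form into $J$-invariant and $J$-anti-invariant parts. The inequality $\gamma\geq\gamma'$ means $\gamma(v,Jv)\geq\gamma'(v,Jv)$ for all $v$.

Let $h$ be a $J$-Hermitian metric with fundamental form $\omega_h$. We measure $2$-forms in the operator norm. Note that $0\leq\xi\wedge\xi^c\leq|\xi|_h^2\,\omega_h$.

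Let $\omega$ be a compatible symplectic form, with metric $g$. Put $\tr\gamma=2\gamma\wedge\omega/\omega^2$ and $\Delta\psi=\tr dd^c\psi$. Then $\tr(\xi\wedge\xi^c)=|\xi|_g^2$. Since $d\omega=0$, Stokes' theorem gives
\begin{equation}\label{parts}
\int\phi\,\Delta\psi\;\omega^2=-\int\langle d\phi,d\psi\rangle_g\,\omega^2,\qquad
\Big|\int\phi\,\tr(d\xi)\,\omega^2\Big|\leq\int|d\phi|_g|\xi|_g\,\omega^2 .
\end{equation}
Write $\omega^2=e^F\omega_h^2$, $u=2\omega\wedge\omega_h/\omega_h^2$ and $\lambda=\tr\omega_h$. Then
\begin{equation}\label{traces}
\lambda=e^{-F}u,\qquad u\geq2e^{F/2},\qquad |d\phi|_h\leq u^{1/2}|d\phi|_g .
\end{equation}

\subsection{The canonical connection}
The canonical connection $\nabla$ of $(J,h)$ preserves $J$ and $h$, and its torsion satisfies $T(Jy,v)=T(y,Jv)$. With $N(y,v)=[Jy,Jv]-[y,v]-J[Jy,v]-J[y,Jv]$, it follows that
\begin{equation}\label{torsion}
T(y,Jy)=0,\qquad T(y,v)+JT(y,Jv)=\tfrac12N(y,v).
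\end{equation}
The tensor $N$ is complex antilinear in each variable.

The next inequality is due to Tosatti, Weinkove and Yau \cite[Section 3]{TWY}. We recall the proof, since it is essential that $A$ is independent of $F$.

\begin{lemma}\label{bochner}
There is $A\geq1$, depending only on bounds for $N$ and for the curvature of $\nabla$, such that
$$
\Delta\log u\geq-A\lambda-C
$$
for every compatible symplectic form $\omega$. The constant $C$ depends on $J$, $h$ and $F$.
\end{lemma}
\begin{proof}
Let $\tilde R$ be the curvature of the canonical connection of $g$. The two canonical connections agree on $T^{1,0}M$ in $(0,1)$ directions. So the identity $(T^{1,0}M,h)\to(T^{1,0}M,g)$ has vanishing $(0,1)$ derivative, and its squared norm is $u$. The Bochner formula and the Cauchy--Schwarz inequality give
$$
\tfrac12\Delta\log u\geq-u^{-1}h^{i\bar j}g^{k\bar l}\tilde R_{k\bar li\bar j}-C_0\lambda,
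$$
where $C_0$ bounds the curvature of $\nabla$.

As $d\omega=0$, the torsion of the connection of $g$ is $N/4$. By the first Bianchi identity, $\tilde R(e_k,\bar e_l)e_i-\tilde R(e_i,\bar e_l)e_k$ is then quadratic in $N$ and independent of $g$. Using this identity and its conjugate, we may replace $\tilde R_{k\bar li\bar j}$ by $\tilde R_{i\bar jk\bar l}$ in the contraction, with an error $O(|N|_h^2(u\lambda+1))$. Finally, $g^{k\bar l}\tilde R_{i\bar jk\bar l}$ is the first Ricci form of $h$ minus $F_{i\bar j}$. Now use \eqref{traces}.
\end{proof}

We fix $A$ so that it works for all pairs $(J,h)$ near the one under consideration. For the higher order estimates we use the following result.

\begin{theorem}[{\cite[Theorem 1]{TWY}}]\label{higher}
In the situation of the Conjecture, define $\varphi$ by $\Delta\varphi=2-\tr\Omega$ and $\sup\varphi=0$. For any $\alpha>0$, the form $\omega$ is bounded in $C^\infty$ in terms of $\Omega$, $J$, $\sigma$, $\alpha$ and an upper bound for $\int e^{-\alpha\varphi}\Omega^2$.
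\end{theorem}

\subsection{The continuity method}
\begin{lemma}[\cite{D2}]\label{continuity}
Let $H$ be maximal positive definite. For given $(J,\sigma)$, equation \eqref{CY} has at most one compatible solution with class in $H$. The set of $(J,\sigma)$ for which it has one is open.
\end{lemma}
\begin{proof}
The difference of two solutions is invariant, and its wedge product with their sum is zero. Its square is therefore negative wherever the difference is non-zero. Since its class lies in $H$, it vanishes.

The linearization of the equations $\omega^-=0$, $\omega^2=\sigma$ sends a closed form with class in $H$ to its self-dual part for $g$. By Hodge theory this is an isomorphism on H\"older spaces, because $H$ projects isomorphically onto the self-dual harmonic forms. Apply the implicit function theorem and elliptic regularity.
\end{proof}

Thus solvability propagates along any path of data on which the solutions are bounded in $C^\infty$.

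\section{A criterion for the a priori estimates}\label{criterion}
\begin{definition}\label{controlled}
A compatible symplectic form $\omega$ is \emph{$\Lambda$-controlled} with respect to $h$ if there are $\delta\in[\Lambda^{-1},1]$ and smooth $\Theta$, $\psi$, $\xi$ such that
\begin{equation}\label{control}
\omega=\Theta+dd^c\psi+d\xi,\qquad|\Theta|_h\leq\Lambda,\qquad
\Theta\geq\delta\,\omega_h+\frac{4A}{\delta}\,\xi\wedge\xi^c .
\end{equation}
\end{definition}

The volume form of $\omega$ does not appear in this condition.

\begin{theorem}\label{estimate}
Let $\Omega$ tame $J$, and let $\omega\in[\Omega]$ be a $\Lambda$-controlled solution of \eqref{CY}. Then $\omega$ is bounded in $C^\infty$ in terms of $\Lambda$, $h$, $\Omega$, $J$ and $\sigma$.
\end{theorem}
\begin{proof}
The constants $C$ depend on the listed data. Integrals of functions are taken with respect to $\sigma$. Note that \eqref{control} implies $|\xi|_h\leq C$, and that $\int u\leq C\int\omega\wedge\Omega\leq C$.

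\emph{Step 1: the potential.} The operator $L\psi=dd^c\psi\wedge\Omega/\Omega^2$ is elliptic, kills constants, and satisfies $\int L\psi\,\Omega^2=0$. So it has a Green function $G\geq0$ with $G(x,\cdot)$ bounded in $W^{1,1}$. If $\bar\psi$ is the mean of $\psi$, then
$$
\psi(x)-\bar\psi=-\int G(x,\cdot)\,(\omega-\Theta-d\xi)\wedge\Omega\leq C .
$$
Here we used $\omega\wedge\Omega\geq0$ and integrated the last term by parts. Normalizing $\sup\psi=0$, we get $\int|\psi|\leq C$.

\emph{Step 2: an $L^5$ bound for $u$.} Put $B=2A/\delta$ and $w=\log u-B\psi$. Taking the trace of \eqref{control} gives
$$
2\geq\delta\lambda+2B|\xi|_g^2+\Delta\psi+\tr d\xi .
$$
With Lemma \ref{bochner}, this yields
$$
\Delta w\geq A\lambda+2B^2|\xi|_g^2+B\tr d\xi-C .
$$
Multiply by $e^{4w}$ and integrate. By \eqref{parts},
$$
\int e^{4w}\big(4|dw|_g^2+A\lambda+2B^2|\xi|_g^2\big)\leq C\int e^{4w}+4B\int e^{4w}|dw|_g|\xi|_g .
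$$
Since $4B|dw|_g|\xi|_g\leq2|dw|_g^2+2B^2|\xi|_g^2$, the terms with $\xi$ cancel, and
\begin{equation}\label{energy}
\int e^{4w}\big(|dw|_g^2+u\big)\leq C\int e^{4w}.
\end{equation}
By \eqref{traces} and the Cauchy--Schwarz inequality, $\int|de^{4w}|_h\leq C\int e^{4w}$. The Sobolev embedding $W^{1,1}\subset L^{4/3}$ for the fixed metric $h$ gives $\|e^{4w}\|_{4/3}\leq C\int e^{4w}$. Hence, for every $s>0$,
$$
\int e^{4w}\leq Ce^{4s}+C\,\mathrm{vol}\{w>s\}^{1/4}\int e^{4w}.
$$
Step 1 gives $\int|w|\leq C$, so for a fixed large $s$ the last term can be absorbed. Thus $\int e^{4w}\leq C$. Since $\psi\leq0$, inequality \eqref{energy} now gives $\int u^5\leq C$.

\emph{Step 3: iteration.} By Lemma \ref{bochner} and \eqref{traces}, $\Delta\log u\geq-Cu$. Multiplying by $u^q$, $q\geq1$, we get $q\int u^q|d\log u|_g^2\leq C\int u^{q+1}$. As in Step 2, it follows that
$$
\Big(\int u^{4q/3}\Big)^{3/4}\leq Cq\int u^{q+1}.
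$$
Put $p_j=4+(4/3)^j$ and $I_j=\int u^{p_j}$. Taking $q=p_j-1$ gives $I_{j+1}\leq(Cp_jI_j)^{4/3}$, and $I_0\leq C$ by Step 2. So $(3/4)^j\log I_j\leq C$ for all $j$, which implies $\sup u\leq C$.

The metric $g$ is now uniformly equivalent to $h$. The function $\varphi$ of Theorem \ref{higher} solves a uniformly elliptic equation in divergence form with bounded right-hand side, so it has bounded oscillation. That theorem completes the proof.
\end{proof}

\section{Potentials for compatible forms}\label{potentials}
Let $\exp$ be the exponential map of $\nabla$, and let $B_r\subset T_xM$ be the ball of radius $r$. For a compatible symplectic form $\omega$, put
$$
\nu_r(\omega)=r^{-2}\sup_{x\in M}\int_{\exp_x(B_r)}\omega\wedge\omega_h .
$$

\begin{theorem}\label{decomposition}
There are constants $r_0$ and $C$, locally uniform in $(J,h)$, and operators $S_r$ on $2$-forms, $0<r\leq r_0$, with the following properties. Each $S_r$ has a smooth kernel depending continuously on $(J,h)$, and $S_r\gamma\to\gamma$ uniformly as $r\to0$ for each smooth closed $\gamma$. For every compatible symplectic form $\omega$ there are smooth $\psi$, $\xi$ with
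\begin{gather}
\omega=S_r\omega+dd^c\psi+d\xi,\qquad|\xi|_h\leq C\big(\sup|N|_h+r\big)\,\nu_r(\omega),\label{dec}\\
\|\psi\|_{L^1}+\nu_r(\omega)\leq C\int\omega\wedge\omega_h .\label{mass}
\end{gather}
\end{theorem}

The proof occupies the rest of this section. Fix $x\in M$. For $y\in T_xM$ write $\rho=|y|$, and let $P$ be parallel transport along $t\mapsto\exp_x(ty)$. Let $V_v(y)$ be the derivative of $\exp_x(y)$ when $x$ moves with velocity $v$ and $y$ is parallel. The Jacobi equation and \eqref{torsion} give
\begin{equation}\label{jacobi}
\begin{gathered}
V_v(y)=P\big(v+T(y,v)+O(\rho^2|v|)\big),\qquad d\exp_x=P\,(1+O(\rho)),\\
(d\exp_x)_y(y)=Py,\qquad(d\exp_x)_y(Jy)=P\big(Jy+O(\rho^3)\big).
\end{gathered}
\end{equation}
On $B_{r_0}\subset T_xM\cong\C^2$ we have two forms, $\omega_x=\exp_x^*\omega$ and $\hat\omega=P^*\omega$. The first is closed. The second is positive of type $(1,1)$ for the constant structure $J_x$. They satisfy $|\omega_x-\hat\omega|\leq C\rho|\hat\omega|$.

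\subsection{Monotonicity}
We need the following version of Lelong's monotonicity formula. Let $\tr_0$ denote the trace with respect to $h_x$, and put $\mu(s)=s^{-2}\int_{B_s}\tr_0\hat\omega\,dy$.

\begin{lemma}\label{lelong}
If $r_0$ is small and $s\leq r\leq r_0$, then $\mu(s)\leq2\mu(r)$. Moreover,
$$
\int_{B_r}\rho^{-1}|\hat\omega|\,dy\leq Cr\mu(r),\qquad\int_{B_r}\rho^{-4}|\omega_x(y,Jy)|\,dy\leq C\mu(r).
$$
\end{lemma}
\begin{proof}
On the sphere $\rho=s$ we have $d^c\log\rho^2=s^{-2}d^c\rho^2$. Since $\omega_x$ is smooth and closed, Stokes' theorem gives $\int_{B_s}\omega_x\wedge dd^c\log\rho^2=s^{-2}\int_{B_s}\omega_x\wedge dd^c\rho^2$, that is,
$$
\int_{B_s}\rho^{-4}\omega_x(y,Jy)\,dy=s^{-2}\int_{B_s}\tr_0\omega_x\,dy .
$$
Let $\mu^*=\sup_{s\leq r}\mu(s)$. Summing over dyadic shells gives $\int_{B_s}\rho^{-1}|\hat\omega|\,dy\leq Cs\mu^*$. Replacing $\omega_x$ by $\hat\omega$ in the identity, we obtain
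$$
\int_{B_s}\rho^{-4}\hat\omega(y,Jy)\,dy=\mu(s)+O(s\mu^*).
$$
The integrand is non-negative, so $\mu^*\leq\mu(r)+Cr\mu^*$. All the assertions follow.
\end{proof}

Since $\sup_x\mu(r)$ is comparable to $\nu_r(\omega)$, comparison with $r=r_0$ proves the bound on $\nu_r$ in \eqref{mass}.

\subsection{The primitive and the potential}
Let $U$ be the Mathai--Quillen Thom form of $(TM,h,\nabla)$ \cite{MQ}, pulled back by a radial map and rescaled so as to be supported in $\{\rho<r\}$. It is closed, and all its components have even horizontal degree. Its purely vertical component is $k(\rho)\,dy$, with $0\leq k\leq Cr^{-4}$ and $\int k\,dy=1$. Define
$$
S_r\gamma=\pi_*(\exp^*\gamma\wedge U),
$$
where $\pi_*$ is integration along the fibres of $TM$. This operator has a smooth kernel, because $(\pi,\exp)$ is an embedding near the zero section.

Apply the homotopy formula to $(x,y)\mapsto\exp_x(ty)$, $0\leq t\leq1$. The resulting primitive is a $1$-form on $M$, so only the vertical component of $U$ contributes to it. After the substitution $y\to y/t$, we get
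\begin{equation}\label{alpha}
\omega=S_r\omega+d\alpha,\qquad\alpha(v)=\int m(\rho)\,\gamma_v(y)\,dy .
\end{equation}
Here $\gamma_v$ is the $1$-form $z\mapsto\omega(V_v,d\exp_x(z))$ on $B_r$, and
$$
m(\rho)=\rho^{-4}\int_\rho^\infty k(s)s^3\,ds,\qquad 4m+\rho m'=-k,\qquad |m|+\rho|m'|\leq C\rho^{-4}.
$$
Formula \eqref{alpha} holds for any smooth closed form. For a fixed form, $\alpha=O(r)$ in $C^1$, which proves the convergence of $S_r$.

Put $q(\rho)=-\rho^{-4}\int_\rho^\infty m(s)s^3\,ds$, so that $4q+\rho q'=m$, and define
$$
\psi(x)=\int q(\rho)\,\omega_x(y,Jy)\,dy .
$$
This function is smooth. Since $\rho^2|q|\leq C\rho^{-2}\log(r/\rho)$ is integrable on $B_r$, it satisfies \eqref{mass}.

Consider the commuting vector fields $Z=y$ and $R=Jy$ on $T_xM$. When $x$ moves with velocity $v$ and tangent spaces are identified by parallel transport, Cartan's formula shows that the derivative of $\omega_x$ is $d\gamma_v$. Hence
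$$
d\psi(v)=\int q\,\big(Z\gamma_v(R)-R\gamma_v(Z)\big)\,dy=-\int m\,\gamma_v(Jy)\,dy .
$$
Indeed, $R$ preserves $q\,dy$, the divergence of $qZ$ is $m$, and there is no boundary term at the origin. Thus $\xi=\alpha-d^c\psi$ satisfies the identity in \eqref{dec}, and
$$
\xi(v)=\int m\,\big(\gamma_v(y)-\gamma_{Jv}(Jy)\big)\,dy .
$$
Let $|v|=1$. By \eqref{jacobi}, \eqref{torsion} and the invariance of $\hat\omega$,
\begin{align*}
\gamma_v(y)-\gamma_{Jv}(Jy)&=\hat\omega\big(v+T(y,v),y\big)-\hat\omega\big(Jv+T(y,Jv),Jy\big)+O(\rho^3|\hat\omega|)\\
&=\tfrac12\,\omega_x\big(N(y,v),y\big)+O(\rho^3|\hat\omega|).
\end{align*}
By Lemma \ref{lelong}, therefore,
\begin{equation}\label{xi}
\xi(v)=\frac12\int m\,\omega_x\big(N(y,v),y\big)\,dy+O(r\mu(r)).
\end{equation}

\subsection{The cancellation}
The integrand in \eqref{xi} has size $\rho^{-2}|\hat\omega|$, and each dyadic shell could contribute a term comparable to $\mu(r)$. The antilinearity of $N$ prevents these terms from adding up.

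\begin{lemma}\label{cancel}
If $W$ is a complex antilinear endomorphism of $T_xM$, then
$$
\Big|\int m\,\omega_x(Wy,y)\,dy\Big|\leq C|W|\,\mu(r).
$$
\end{lemma}
\begin{proof}
Let $X=-JWy$. This vector field is divergence free, commutes with $Z$, and satisfies $[R,X]=-2Wy$. So the equation $d\omega_x(Z,R,X)=0$ reads
$$
Z\omega_x(R,X)-R\omega_x(Z,X)+X\omega_x(Z,R)+2\omega_x(Wy,y)=0 .
$$
Multiply by $m$ and integrate by parts, using $4m+\rho m'=-k$. We get
$$
2\int m\,\omega_x(Wy,y)\,dy=-\int k\,\omega_x(Jy,X)\,dy+\int\frac{m'}{\rho}\langle X,y\rangle\,\omega_x(y,Jy)\,dy .
$$
The first term on the right is at most $C|W|\mu(r)$, since $k\leq Cr^{-4}$. The second is at most $C|W|\int_{B_r}\rho^{-4}|\omega_x(y,Jy)|\,dy$, and Lemma \ref{lelong} applies.
\end{proof}

Taking $Wy=N(y,v)$ in \eqref{xi} completes the proof of Theorem \ref{decomposition}.

\section{Stability of the Calabi--Yau theorem}\label{stability}
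In this section $\omega_0$ is compatible with $J_0$. For $J$ near $J_0$, the form $\omega_0$ tames $J$, and we take $\omega_h$ to be the $J$-invariant part of $\omega_0$. Harmonic representatives of classes near $[\omega_0]$ provide a compact family of taming forms to use in Theorem \ref{estimate}.

Taking $\delta=1/2$ in Definition \ref{controlled} shows that, for $J$ near $J_0$, a form $\omega=\Theta+dd^c\psi+d\xi$ is $2$-controlled as soon as
\begin{equation}\label{small}
|\Theta-\omega_0|\leq\tfrac18,\qquad 32A\,|\xi|_h^2\leq1 .
\end{equation}

\subsection{K\"ahler surfaces}\label{kahler}
\begin{prop}\label{nearkahler}
Suppose $J_0$ is integrable. If $J$ is close enough to $J_0$, then every $J$-compatible symplectic form whose class is close enough to $[\omega_0]$ is $2$-controlled.
\end{prop}
\begin{proof}
Let $J_i\to J_0$ in $C^\infty$, and let $\omega_i$ be $J_i$-compatible with $[\omega_i]\to[\omega_0]$. It suffices to show that some $\omega_i$ is $2$-controlled.

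The masses $\int\omega_i\wedge\omega_0$ are bounded. So a subsequence converges weakly to a closed current $\omega_\infty\in[\omega_0]$, of type $(1,1)$ for $J_0$. By the $\partial\db$-lemma, $\omega_\infty-\omega_0$ is $dd^c$ of a distribution.

Fix a small $r$. A subscript $i$ will indicate operators defined by $J_i$. Theorem \ref{decomposition} gives
$$
\omega_i=S_{r,i}\,\omega_i+dd^c_i\psi_i+d\xi_i,\qquad\limsup_i\,\sup|\xi_i|\leq C_1r,
$$
with $C_1$ independent of $r$, because $N_{J_i}\to0$. The forms $S_{r,i}\,\omega_i$ converge smoothly to $\Gamma=S_r\omega_\infty$. Passing to weak limits of $\psi_i$ and $\xi_i$, we obtain
$$
\Gamma=\omega_0+dd^c\chi-d\xi_\infty,\qquad|\xi_\infty|\leq C_1r,
$$
where $\chi$ is a distribution.

Apply the Hodge heat operator of the K\"ahler metric for a short time $\tau$. It fixes $\omega_0$, commutes with $d$ and $d^c$, and has norm at most $e^{C\tau}$ on bounded $1$-forms. Therefore
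$$
\Gamma_\tau=\omega_0+dd^c\chi_\tau-d\xi_\tau,
$$
with $\chi_\tau$ and $\xi_\tau$ smooth. For small $\tau$ we have $|\xi_\tau|\leq2C_1r$ and, since $\Gamma$ is smooth, $|\Gamma-\Gamma_\tau|\leq1/16$. Now write
$$
\omega_i=\Theta_i+dd_i^c(\psi_i+\chi_\tau)+d(\xi_i-\xi_\tau),\qquad
\Theta_i=S_{r,i}\,\omega_i-dd_i^c\chi_\tau+d\xi_\tau .
$$
The forms $\Theta_i$ converge uniformly to $\omega_0+\Gamma-\Gamma_\tau$. If $r$ was chosen with $32A(4C_1r)^2\leq1$, then \eqref{small} holds for large $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The first assertion follows from Proposition \ref{nearkahler} and Theorem \ref{estimate}.

For the second, $H=\R[\omega_0]\oplus H^-_{J_0}(M)$ is maximal positive definite. By scaling, we may assume $\int\sigma=\int\omega_0^2$. Let $\omega$ be a solution with $[\omega]=s[\omega_0]+[\vartheta]$, where $\vartheta$ is the real part of a $J_0$-holomorphic $2$-form. Then $(1-s^2)\int\omega_0^2=\int\vartheta^2$. Also $s>0$, because $\omega_0$ tames $J$. So $s\leq1$ and $\omega$ has bounded mass. Only the $J$-invariant part of $\vartheta$ pairs with $\omega$, so
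$$
\|\vartheta\|_{L^2}^2\leq C\int\omega\wedge\vartheta\leq C\,\|J-J_0\|_{C^0}\|\vartheta\|_{L^2}.
$$
Thus, after shrinking $\mathcal U$, we have $[\omega]\in\mathcal V$ whatever $\sigma$ is. Take $\mathcal U$ path connected and apply Lemma \ref{continuity} along a path from $(J_0,\omega_0^2)$ to $(J,\sigma)$.
\end{proof}

\subsection{Perturbing the volume form in $L^1$}\label{L1}
\begin{proof}[Proof of Theorem \ref{B}]
Let $J_i\to J_0$ in $C^\infty$ and $\sigma_i\to\omega_0^2$ in $L^1$, and let $\omega_i$ be solutions with classes in $H$. Let $a_i,b_i$ be the eigenvalues of $\omega_i$ with respect to $\omega_{h_i}$. Then $a_ib_i\to1$ in $L^1$, and
\begin{align*}
0\leq([\omega_i]-[\omega_0])^2&=\int\sigma_i+\int\omega_0^2-\int(a_i+b_i)\,\omega_{h_i}^2\\
&=o(1)-\int\big(\sqrt{a_i}-\sqrt{b_i}\big)^2\omega_{h_i}^2 .
\end{align*}
Hence $[\omega_i]\to[\omega_0]$ and $\omega_i\to\omega_0$ in $L^1$.

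For fixed $r$, it follows that $\limsup\nu_r(\omega_i)\leq Cr^2$ and that $S_{r,i}\,\omega_i\to S_r\omega_0$ uniformly. If $r$ is small, the decomposition \eqref{dec} of $\omega_i$ therefore satisfies \eqref{small} for large $i$.

So for suitable $\mathcal U$ and $\varepsilon$, all solutions with class in $H$ are $2$-controlled and have class near $[\omega_0]$. Conclude by Theorem \ref{estimate} and Lemma \ref{continuity}, joining $\omega_0^2$ to $\sigma$ by a segment.
\end{proof}

\section{Pseudo-holomorphic Lefschetz fibrations}\label{fibrations}
We now prove Theorem \ref{C}, taking $\omega_h=\theta$. Here $\xi$ will not be small. We shall arrange that it is the sum of a small form and a bounded horizontal form, so that the term $t\beta$ absorbs it in \eqref{control}.

\subsection{A normal form}
Let $\Sigma^\circ$ be the set of regular values. Choose unions of discs $D_0\Subset D_1\Subset D_2$ around the critical values, with $J$ integrable over a neighbourhood of $\overline{D_2}$. A subscript $F$ denotes an operator along the fibres.

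Every $c\in H'$ vanishes on the fibres, and the fibres are irreducible. So $c$ has a closed representative $\gamma_c$, linear in $c$, which vanishes over $D_2$ and restricts to zero on every fibre. To obtain it, first cut off a primitive near the singular fibres, and then subtract the differential of a fibrewise primitive.

The spaces $H^1(F_z,\mathcal O)$ form a complex vector bundle $E\to\Sigma$. Over $D_2$ it is the holomorphic bundle $R^1f_*\mathcal O$, by Grauert's base change theorem \cite[I.8]{BHPV}. Moreover, $H^1(f^{-1}D_j,\mathcal O)=H^0(D_j,E)$ for $j=0,2$.

Choose a $C^\infty(\Sigma,\C)$-linear map $a\mapsto\eta_a$ from sections of $E$ to $(0,1)$-forms on $M$ such that:
\begin{itemize}
\item $\eta_a|_{F_z}$ represents $a(z)$ for all $z$, and is harmonic for $z\notin D_1$;
\item over $D_0$, the form $\eta_a$ is $\db$-closed whenever $a$ is holomorphic.
\end{itemize}
Such a map is obtained by patching, with a partition of unity on $\Sigma$, harmonic representatives and $\db$-closed representatives of a holomorphic frame. Put $\xi_a=\eta_a+\overline{\eta_a}$. Then $d\xi_a$ restricts to zero on the fibres outside $D_1$.

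A real $1$-form $\zeta$ is \emph{horizontal} if locally $\zeta=b\,d\bar z+\bar b\,dz$, where $z$ is a holomorphic coordinate on $\Sigma$ and $b$ is a function on $M$. It is \emph{normalized} if it vanishes over $D_0$ and $b$ has mean zero on each fibre.

\begin{lemma}\label{normal}
Let $\gamma=\gamma_c+d\alpha$ be $J$-invariant, with $c\in H'$. Let $a(z)$ be the class of $\alpha^{0,1}|_{F_z}$. Then $a$ is holomorphic over $D_2$, and
\begin{equation}\label{nf}
\gamma=\gamma_c+d\xi_a+dd^c\psi+d\zeta
\end{equation}
for a smooth function $\psi$ and a normalized horizontal form $\zeta$.
\end{lemma}
\begin{proof}
Over $D_2$ the form $\alpha^{0,1}$ is $\db$-closed, so $a$ is holomorphic there. The form $\alpha^{0,1}-\eta_a$ is $\db$-exact over $D_0$, and is $\db$-exact on each regular fibre. Over $D_0\cap\Sigma^\circ$ the two primitives differ by a function of $z$. Patching them gives
$$
\alpha^{0,1}=\eta_a+\db\phi+b\,d\bar z,
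$$
with $b$ constant on the fibres over $D_0$.

The term $\db\phi$ contributes $dd^c\operatorname{Im}\phi$ to $d\alpha$. The fibrewise mean of $b$ contributes the pull-back of an exact $2$-form on $\Sigma$, which is $dd^c$ of a function. What remains of $b$ defines $\zeta$.
\end{proof}

\subsection{The equation on the base}
Over $\Sigma^\circ$, a $(0,2)$-form can be written $d\bar z\wedge\upsilon$. Taking the Dolbeault class of $\upsilon$ on each fibre gives an $E$-valued $(0,1)$-form on $\Sigma^\circ$. Let $\mathcal D(a,c)$ be the form obtained in this way from $(\gamma_c+d\xi_a)^{0,2}$.

If $a=\sum a_je_j$ in a local frame, then $(d\xi_a)^{0,2}$ is $\sum\db a_j\wedge\eta_{e_j}$ plus terms of order zero in $a$. Over $D_0$ we have $\mathcal D(a,c)=\db a$. Thus $\mathcal D$ is a real-linear Cauchy--Riemann operator on the closed surface $\Sigma$, extended by the finite-dimensional space $H'$.

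Let $\|\gamma\|_F$ be the supremum of $\int_F|\gamma|$ over the regular fibres.

\begin{lemma}\label{horizontal}
In the situation of Lemma \ref{normal},
$$
\sup|\mathcal D(a,c)|\leq C\|\gamma\|_F,\qquad\sup|b|\leq C\big(\|\gamma\|_F+\sup|a|+|c|\big),
$$
where $b$ is the coefficient of $\zeta$.
\end{lemma}
\begin{proof}
The form $(dd^c\psi)^{0,2}$ is obtained by applying $N$ to $\partial\psi$. Since $f$ is pseudo-holomorphic, $N$ takes vertical values. Hence $(dd^c\psi)^{0,2}=d\bar z\wedge n\,\partial_F\psi$, where $n$ is a smooth tensor vanishing over $D_2$. The $(0,2)$ part of \eqref{nf} is
\begin{equation}\label{02}
d\bar z\wedge\db_Fb=(\gamma_c+d\xi_a)^{0,2}+d\bar z\wedge n\,\partial_F\psi .
\end{equation}
On the fibres outside $D_1$, equation \eqref{nf} restricts to $dd^c_F\psi=\gamma|_F$. So $\partial_F\psi=\int\partial_wG(w,w')\,\gamma(w')$, where $G$ is the Green function of the fibre. In a holomorphic coordinate, $\partial_wG$ is a constant multiple of $(w-w')^{-1}$ plus a bounded term, uniformly over this compact family of fibres. Thus $\int_F|\partial_F\psi|\leq C\|\gamma\|_F$. Taking classes in \eqref{02} proves the first inequality.

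It follows that $(\gamma_c+d\xi_a)^{0,2}$ is bounded by the right-hand side of the second inequality. The operator on a fibre which recovers a function of mean zero from its $\db$, and kills harmonic forms, is bounded on $L^\infty$. So it remains to check that it sends $n\,\partial_wG(\cdot,w')$ to a function bounded uniformly in $w'$. This holds because
$$
\frac{n(w)}{w-w'}=\frac{\partial}{\partial\bar w}\Big(n(w')\,\frac{\bar w-\bar w'}{w-w'}\Big)+O(1),
$$
and the function in parentheses is bounded.
\end{proof}

The next lemma is a Hodge index argument.

\begin{lemma}\label{kernel}
If $\mathcal D(a,c)=0$, then $c=0$, and there is a closed real $1$-form $\alpha_0$ on $M$ such that $\alpha_0^{0,1}|_{F_z}$ represents $a(z)$ for all $z$.
\end{lemma}
\begin{proof}
By elliptic regularity $a$ is smooth. Solving $\db_F$ on each fibre, we find a normalized horizontal $\zeta$ such that $\gamma=\gamma_c+d(\xi_a+\zeta)$ is $J$-invariant. On each regular fibre, take the Hodge decomposition
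$$
\xi_a|_F=d_F\phi+d_F^c\chi_\infty+\hat a,
$$
with $\hat a$ harmonic. Then $d_F\chi_\infty=0$ outside $D_1$, and $\int_F|d\chi_\infty|^2\leq\int_F|\xi_a|^2\leq C$.

Put $\theta_t=\theta+t\beta$. Since $c$ is orthogonal to $[\theta]$ and $[\beta]$, there is a function $\chi_t$ on $M$ such that $\gamma_t=\gamma-dd^c\chi_t$ satisfies $\gamma_t\wedge\theta_t=0$. Let $\mathcal E(\chi)=\int d\chi\wedge d^c\chi\wedge\beta$ be the fibrewise Dirichlet energy. As $\gamma|_F=dd_F^c\chi_\infty$, the function $\chi_t$ minimizes
$$
\frac t2\,\mathcal E(\chi-\chi_\infty)+\frac12\int d\chi\wedge d^c\chi\wedge\theta+\int\chi\,\gamma\wedge\theta .
$$
The sum of the last two terms is bounded below, by the Poincar\'e inequality. Cutting off $\chi_\infty$ near the critical values shows that $\mathcal E(\chi-\chi_\infty)$ has infimum zero over smooth $\chi$. Hence $\mathcal E(\chi_t-\chi_\infty)\to0$ as $t\to\infty$.

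Now $\gamma_t^-=-(dd^c\chi_t)^-$ is bounded by $C|d_F\chi_t|$ and vanishes over $D_2$. So it tends to zero in $L^2$. On the other hand,
$$
0\leq c^2=\int(\gamma_t^-)^2+\int(\gamma_t^+)^2,\qquad(\gamma_t^+)^2\leq0 .
$$
Therefore $c=0$ and $\int(\gamma_t^+)^2\to0$.

Over $\Sigma^\circ$, split $TM$ into the vertical bundle and its $\theta$-orthogonal complement. Write $\theta=\theta^v+q\beta$, with $q>0$, and $\gamma_t^+=v\,\theta^v+\kappa+p\,\beta$, where $\kappa$ is the mixed component. The condition $\gamma_t\wedge\theta_t=0$ gives $p=-(q+t)v$. So
$$
-(\gamma_t^+)^2=2(q+t)v^2\,\theta^v\wedge\beta-\kappa^2,
$$
and $-\kappa^2$ is a positive definite quadratic form in $\kappa$. Thus $v$ and $\kappa$ tend to zero in $L^2_{\rm loc}$.

Let $e$ be a closed $1$-form over a disc in $\Sigma^\circ$, and let $\upsilon$ be a $1$-form compactly supported in that disc. Since $\beta\wedge f^*\upsilon=0$, we have $\int\gamma_t\wedge f^*\upsilon\wedge e\to0$. As $\gamma_t=d(\xi_a+\zeta-d^c\chi_t)$, integration by parts shows that the same integral tends to
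$$
\int_\Sigma\Big(\int_F\hat a\wedge e\Big)\,d\upsilon .
$$
So $\int_F\hat a\wedge e$ is constant. This means that $[\hat a]$ is a flat section of $R^1f_*\R$ over $\Sigma^\circ$.

By the Picard--Lefschetz formula, $[\hat a]$ vanishes on the vanishing cycles, which are non-separating. It therefore extends to a section of $R^1f_*\R$ over $\Sigma$. Since $[\beta]\neq0$, the Leray spectral sequence shows that $H^1(M;\R)\to H^0(\Sigma,R^1f_*\R)$ is onto. This gives $\alpha_0$. It induces $a$ over $\Sigma^\circ$, and hence everywhere by continuity.
\end{proof}

\subsection{Control for small fibres}
\begin{lemma}\label{relative}
Let $a$ be a holomorphic section of $E$ over $D_2$. There are $\delta\in(0,1/3]$ and a smooth function $\chi$ on $M$, supported over $\overline{D_1}$, such that $\theta+d\xi_a+dd^c\chi\geq3\delta\,\theta$ on $\ker df$ over $D_2$.
\end{lemma}
\begin{proof}
On regular fibres we may use $-\chi_\infty$, normalized to have mean zero, where $\chi_\infty$ is as in the proof of Lemma \ref{kernel}. The condition is preserved by partitions of unity on $\Sigma$, and strict positivity on $\ker df$ is an open condition. So it suffices to achieve strict positivity along each singular fibre $F_0$.

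Let $p_1,p_2$ be the preimages of the node in the normalization of $F_0$. On the normalization, solve $dd^c\chi_1=-d\xi_a$. The smooth functions $\chi_2$ with $\theta+dd^c\chi_2\geq0$ form a convex set. Regularized Green functions with pole at $p_1$ or $p_2$ show that $\chi_2(p_1)-\chi_2(p_2)$ takes all real values on this set. So we can choose $\chi_2$ such that $\chi_1+\chi_2/2$ has the same value at $p_1$ and $p_2$.

This function extends to a smooth function $\chi$ on $M$, and $\theta+d\xi_a+dd^c\chi\geq\theta/2$ on each branch of $F_0$. Near the node, add a term $\operatorname{Re}(c_0x\bar y)$, $c_0\in\C$, multiplied by a cut-off. This term vanishes on $F_0$. For a suitable $c_0$ it cancels the off-diagonal $(1,1)$ coefficient at the node, and the form is then positive on the whole tangent space there.
\end{proof}

\begin{prop}\label{smallfibres}
There are $t_0$ and $C$ with the following property. For each $t\geq t_0$ there is $\Lambda$ such that every compatible symplectic form $\omega$ with $[\omega]=[\theta+t\beta]+c$, $c\in H'$, is $\Lambda$-controlled and has $|c|\leq C$.
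\end{prop}
\begin{proof}
The form $\gamma=\omega-\theta-t\beta$ is closed and invariant. Since $\omega$ is positive on the fibres, $\|\gamma\|_F\leq2\int_F\theta$, independently of $t$. Write $\gamma=\gamma_c+d\alpha$.

By Lemma \ref{horizontal} and the elliptic estimate for $\mathcal D$, the pair $(a,c)$ is bounded in $W^{1,4}\oplus H'$ modulo $\ker\mathcal D$. By Lemma \ref{kernel}, we can subtract a closed form from $\alpha$ so that $(a,c)$ itself is bounded. Lemma \ref{horizontal} then bounds the coefficient of $\zeta$, so that
$$
\zeta\wedge\zeta^c\leq C\beta .
$$

The sections $a$ obtained in this way, for all $t$ and $\omega$, lie in a compact subset of $C^0(\Sigma,E)$ whose elements are holomorphic over $D_2$. By a finite covering, it suffices to treat those $a$ which are close to a given element $a_*$ of this subset.

Let $\delta$ and $\chi$ be given by Lemma \ref{relative} for $a_*$. For $\epsilon>0$, choose a smooth section $a'$ which equals $a_*$ near $\overline{D_1}$ and satisfies $|a'-a_*|\leq\epsilon$. Put
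$$
\Theta_0=\theta+\gamma_c+d\xi_{a'}+dd^c\chi .
$$
Then $\Theta_0\geq3\delta\theta$ on $\ker df$ over all of $\Sigma$, and $\delta$ does not depend on $\epsilon$. Now $\beta(v,Jv)>0$ for $v\notin\ker df$. By compactness of the unit tangent bundle, $\Theta_0+C_\epsilon\beta\geq2\delta\theta$ for a constant $C_\epsilon$, uniformly for bounded $c$.

By \eqref{nf},
$$
\omega=(\Theta_0+t\beta)+dd^c(\psi-\chi)+d\xi,\qquad\xi=\zeta+\xi_{a-a'} .
$$
If $|a-a_*|\leq\epsilon$, then $\xi\wedge\xi^c\leq C\beta+C\epsilon^2\theta$, with $C$ independent of $\epsilon$. Choose $\epsilon$ with $4AC\epsilon^2\leq\delta^2$. Then the last inequality of \eqref{control} holds for all $t\geq C_\epsilon+4AC/\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
The first assertion follows from Proposition \ref{smallfibres} and Theorem \ref{estimate}.

For the second, $[\theta]$ and $[\beta]$ span a plane of signature $(1,1)$. So $H=\R[\theta+t\beta]\oplus H'$ is maximal positive definite. A solution with class in $H$ has positive area on the fibres, so its class is $s([\theta+t\beta]+c)$ with $s>0$ and $c\in H'$. Apply Proposition \ref{smallfibres} to $\omega/s$. It gives $|c|\leq C$, so $s$ is bounded above and below in terms of $t$ and $\int\sigma$.

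After increasing $t_0$, the forms $\theta+t\beta+\gamma_c$ with $|c|\leq C$ all tame $J$. Theorem \ref{estimate} therefore bounds $\omega$ in $C^\infty$. Apply Lemma \ref{continuity}, starting from the solution $\theta+t\beta$.
\end{proof}

\section{Blow-ups and compact quotients}\label{examples}
\subsection{Symplectic four-manifolds}
\begin{proof}[Proof of Corollary \ref{blowup}]
Every closed symplectic $4$-manifold admits a Lefschetz pencil \cite{D1}. The pencil can be chosen with irreducible fibres \cite{Sm}, and with one critical point on each singular fibre. Blowing up the base points gives $f:M\to S^2$, and the class $\mathfrak a$ dual to an exceptional sphere is positive on the fibres.

Over a disc around each critical value, identify $f$ with a holomorphic degeneration of curves to an irreducible curve with one node. Choose there a K\"ahler form in the restriction of $\mathfrak a$, and choose a complex structure on $S^2$ which agrees with those of the discs. The patching argument of Thurston and Gompf \cite[Section 10.2]{GS} gives a closed form $\theta_0$ which is positive on the fibres and equals these K\"ahler forms over smaller discs.

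Extend the complex structures of the fibres over all of $S^2$. On the $\theta_0$-orthogonal complement of the fibres, define $J$ by lifting the complex structure of the base. Over the smaller discs this is the given integrable structure. So $f$ satisfies Definition \ref{fibration}, and $\theta=\theta_0+C\beta$ is compatible with $J$ for large $C$. Theorem \ref{C} applies.

The last assertion follows from Gompf's theorem \cite{G} that every finitely presented group is the fundamental group of a closed symplectic $4$-manifold.
\end{proof}

\subsection{Quotients of $4$-dimensional Lie groups}
Let $M=\Gamma\backslash G$ be compact, and let $J$ be left-invariant and tamed. By \cite{LT}, there is a left-invariant compatible form $\theta$. Theorem \ref{B} then solves \eqref{CY} for all smooth volume forms which are $L^1$-close to $\theta^2$, with no symmetry assumption.

Suppose moreover that the Lie algebra $\g$ has a $2$-dimensional $J$-invariant ideal containing $[\g,\g]$, whose subgroup meets $\Gamma$ in a lattice. Then $M$ fibres pseudo-holomorphically over a torus, and Theorem \ref{C} applies to all volume forms.

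For example, take $\g=\mathfrak{sol}^3\times\R$, with $[f_4,f_1]=f_1$ and $[f_2,f_4]=f_2$, and let $Jf_1=f_2$, $Jf_3=f_4$. The quotients $M$ are not K\"ahler. When $\Gamma$ is a product lattice, $b^+(M)=1$. For large $t$, every volume form on such an $M$ is then the square of exactly one $J$-compatible symplectic form whose class is a multiple of $[f^{12}+tf^{34}]$.

\begin{thebibliography}{99}
\bibitem{BHPV} W. Barth, K. Hulek, C. Peters, A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.
\bibitem{BFV} E. Buzano, A. Fino, L. Vezzoni, The Calabi--Yau equation on the Kodaira--Thurston manifold, viewed as an $S^1$-bundle over a $3$-torus, \emph{J. Differential Geom.} \textbf{101} (2015).
\bibitem{D1} S. K. Donaldson, Lefschetz pencils on symplectic manifolds, \emph{J. Differential Geom.} \textbf{53} (1999), 205--236.
\bibitem{D2} S. K. Donaldson, Two-forms on four-manifolds and elliptic equations, in \emph{Inspired by S. S. Chern}, World Scientific, 2006, 153--172.
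\bibitem{FLSV} A. Fino, Y. Y. Li, S. Salamon, L. Vezzoni, The Calabi--Yau equation on $4$-manifolds over $2$-tori, \emph{Trans. Amer. Math. Soc.} \textbf{365} (2013).
\bibitem{G} R. E. Gompf, A new construction of symplectic manifolds, \emph{Ann. of Math.} \textbf{142} (1995), 527--595.
\bibitem{GS} R. E. Gompf, A. I. Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.
\bibitem{GP} B. Guo, D. H. Phong, On $L^\infty$ estimates for fully non-linear partial differential equations, \emph{Ann. of Math.} \textbf{200} (2024).
\bibitem{LT} T.-J. Li, A. Tomassini, Almost K\"ahler structures on four dimensional unimodular Lie algebras, \emph{J. Geom. Phys.} \textbf{62} (2012).
\bibitem{MQ} V. Mathai, D. Quillen, Superconnections, Thom classes, and equivariant differential forms, \emph{Topology} \textbf{25} (1986), 85--110.
\bibitem{OA} OpenAI, Taming implies compatibility on four-manifolds, preprint, September 2026, \texttt{github.com/openai/math}.
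\bibitem{Sm} I. Smith, Lefschetz pencils and divisors in moduli space, \emph{Geom. Topol.} \textbf{5} (2001), 579--608.
\bibitem{TWZZ} Q. Tan, H. Wang, J. Zhou, P. Zhu, On tamed almost complex four-manifolds, \emph{Peking Math. J.} \textbf{5} (2022).
\bibitem{Ta} C. H. Taubes, Tamed to compatible: symplectic forms via moduli space integration, \emph{J. Symplectic Geom.} \textbf{9} (2011), 161--250.
\bibitem{TW} V. Tosatti, B. Weinkove, The Calabi--Yau equation on the Kodaira--Thurston manifold, \emph{J. Inst. Math. Jussieu} \textbf{10} (2011).
\bibitem{TWY} V. Tosatti, B. Weinkove, S.-T. Yau, Taming symplectic forms and the Calabi--Yau equation, \emph{Proc. London Math. Soc.} \textbf{97} (2008), 401--424.
\bibitem{WZZZ} K. Wang, Z. Zhang, T. Zheng, P. Zhu, On a generalized Monge--Amp\`ere equation on closed almost K\"ahler surfaces, preprint, 2024.
\bibitem{W} B. Weinkove, The Calabi--Yau equation on almost-K\"ahler four-manifolds, \emph{J. Differential Geom.} \textbf{76} (2007), 317--349.
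\bibitem{Y} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I, \emph{Comm. Pure Appl. Math.} \textbf{31} (1978), 339--411.
\end{thebibliography}
\end{document}
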